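\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\def\p{\partial}
\def\eps{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\ZZ}{\mathsf Z}
\newcommand{\TV}{\operatorname{TV}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Blowup of the total variation for 1D Euler]{Blowup of the total variation for 1D Euler with smooth data and a convex equation of state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct solutions of the one-dimensional non-isentropic Euler equations whose total variation becomes infinite in finite time. The initial data are smooth. The solution forms one $C^{\frac13}$ pre-shock, which develops into one Lax shock. It stays bounded and away from vacuum, and the shock satisfies the one-dimensional stability condition uniformly. By the blowup time the shock strength has oscillated infinitely often with a fixed amplitude, and the pressure, velocity and entropy have no limit from behind the shock. The equation of state is part of the construction. It is smooth, satisfies the Bethe--Weyl conditions, and has a strictly convex entropy. It can be chosen to agree with any given such law, for instance a polytropic one, outside an arbitrarily small set of states, and to have nearly the same density, temperature and sound speed on that set.
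\end{abstract}

\maketitle

\section{Introduction}

A smooth compressible flow typically breaks down by forming a cusp, the \emph{pre-shock}, from which a shock front emerges. For flows that depend on one space variable, both stages are now understood in detail (see \S~\ref{sec:prior}). The next question is whether the solution then stays in $BV$, the class in which the theory of shocks is set. Glimm's theorem says that it does when the variation of the data is below a threshold that depends on the gas. Whether the variation can otherwise blow up is a long-standing problem.

This paper shows that it can, for gases that satisfy the classical thermodynamic and convexity hypotheses. The singularity involves no vacuum, no growth of amplitude and no collision of shocks. It forms on a single shock front, through repeated interaction of the front with the entropy layer that it leaves behind.

\subsection{The compressible Euler equations}

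In one space dimension, conservation of mass, momentum and energy reads
\begin{equation}\label{eq:euler}
\p_t\rho+\p_y(\rho u)=0,\qquad
\p_t(\rho u)+\p_y(\rho u^2+p)=0,\qquad
\p_tE+\p_y\big((E+p)u\big)=0,
\end{equation}
with $E=\rho(e+\frac12u^2)$. The gas is specified by its internal energy $e(v,S)$, a smooth function of the specific volume $v=1/\rho>0$ and the specific entropy $S\in\R$. The pressure and temperature are $p=-e_v$ and $T=e_S$. We speak of a \emph{Bethe--Weyl gas} if
\begin{equation}\label{eq:BW}
e>0,\qquad p>0,\qquad T>0,\qquad p_S>0,\qquad p_{vv}>0,\qquad D^2e>0,
\end{equation}
and if the usual limits hold: $p\to\infty$ as $v\to0$, $p\to0$ as $v\to\infty$, $e,p\to0$ as $S\to-\infty$, and $e,p\to\infty$ as $S\to\infty$. The system is then strictly hyperbolic, both acoustic fields are genuinely nonlinear, and $-\rho S$ is a strictly convex entropy. Polytropic gases are the basic example.

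\begin{theorem}[\bf Main result, abbreviated]\label{thm:soft}
There are a Bethe--Weyl gas and $C^\infty$ initial data, constant on each side of a compact interval, for which \eqref{eq:euler} has an entropy solution with the following behavior. It forms a single $C^{\frac13}$ pre-shock, which develops into a single Lax shock. It stays in a compact set of non-vacuum states. At a finite time $t_*$,
\[
\TV\big((p,u,S)(\cdot,t)\big)\sim\log\frac1{t_*-t}\qquad\text{as }t\uparrow t_* ,
\]
and none of $p,u,S$ has a limit from behind the shock at time $t_*$.

Such a gas can be obtained from any given Bethe--Weyl gas by a modification in an arbitrarily small neighborhood of any given state, with arbitrarily small changes of the density, temperature and sound speed.
\end{theorem}

The theorem does not decide whether blowup occurs for an exactly polytropic gas. Our modification is large in some derivatives, such as $p_S$. It makes the velocity decrease along an arc of a Hugoniot curve, so the gas violates the ``medium condition'' of Smith \cite{Smith}, which characterizes unique solvability of all Riemann problems. The stability constant of our shock is bounded below, but it is small. We do not claim that the blowup is stable, or that the solution is unique among all entropy solutions.

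\subsection{Motivation and prior results}\label{sec:prior}

Neal, Shkoller and Vicol \cite{NSV} described the pre-shock of non-isentropic azimuthal flow by a fractional series, using characteristic coordinates. For plane flow, see \cite{NSV2,CHS}. The shock that issues from a pre-shock was constructed by Lebaud \cite{Lebaud} for the $p$-system, by Yin \cite{Yin} in spherical symmetry, and by Buckmaster, Drivas, Shkoller and Vicol \cite{BDSV} in azimuthal symmetry. These results are local in time.

Global continuation of non-isentropic flows rests on bounds for the total variation. Such bounds are known for small data \cite{Glimm}, for small perturbations of stable shocks \cite{Schochet}, and for nearly isothermal gases \cite{Liu,Temple81}. Bressan \cite[\S~4]{Bressan} discusses the problem for large data.

Blowup is known for other systems. Joly, M\'etivier and Rauch \cite{JMR} found unbounded amplification of the variation in $3\times3$ systems. Jenssen \cite{Jenssen} and Baiti and Jenssen \cite{BJ} obtained finite-time blowup from patterns of reflected waves that repeat at smaller and smaller scales. Caravenna and Spinolo \cite{CS} used such a pattern to produce infinitely many shocks from an open set of smooth data. These systems were designed for the purpose, and Jenssen's has no strictly convex entropy (see \cite{Bressan}). For the $p$-system, Bressan, Chen and Zhang \cite{BCZ} obtained finite-time blowup for approximate solutions in which the wave speeds are allowed to be wrong. We know of no earlier exact solution of the Cauchy problem for \eqref{eq:euler} and \eqref{eq:BW} that stays piecewise smooth until its variation blows up.

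Our starting point is classical. A shock reflects sound with a coefficient that becomes infinite at the one-dimensional stability boundary of D'yakov \cite{Dyakov}; see also \cite{Majda,MP}. Barker, Freist\"uhler and Zumbrun \cite{BFZ} showed that a convex entropy does not keep shocks away from this boundary. We work on its stable side.

\subsection{New ideas}

The solution repeats the following cycle. A forward acoustic pulse of amplitude $\eps A$ overtakes the shock. The shock emits a backward pulse and deposits a layer of entropy, both of amplitude comparable to $A$. The backward pulse crosses the layer and is weakly reflected by it. We arrange for the reflection to be an exact copy of the first pulse, with the same amplitude and a length smaller by a fixed factor. Infinitely many cycles then fit into a finite time, and each adds the same amount to the variation.

To make the copy exact, we solve an inverse problem. We prescribe the forward Riemann variable in characteristic coordinates and treat the sound speed as an unknown. The difficulty is that this sound speed must turn out to be a function of $(p,S)$ alone. Here we use the transversality of the characteristic families, which is also the basis of \cite{NSV}. To leading order $p$ is carried by the backward characteristics, while $S$ is carried by the particle paths. Hence $(p,S)$ are coordinates on the region where the reflection takes place. The pulse is shaped so that these states occur nowhere else in the flow, apart from rescaled copies of that region. The equation of state can then be read off from the solution.

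\section{The Lagrangian formulation}

\subsection{The equations and the enthalpy}

Let $x$ be the mass coordinate. Away from vacuum, \eqref{eq:euler} is equivalent \cite{Wagner} to
\begin{equation}\label{eq:lag}
v_t-u_x=0,\qquad u_t+p_x=0,\qquad (e+\tfrac12u^2)_t+(pu)_x=0,
\end{equation}
and the change of coordinates preserves total variation. We describe a gas by its enthalpy $h(p,S)=e+pv$, defined on $(0,\infty)\times\R$. Then $v=h_p$ and $T=h_S$, and \eqref{eq:BW} becomes
\begin{equation}\label{eq:BWh}
h-ph_p,\quad h_p,\quad h_S,\quad -h_{pp},\quad h_{pS},\quad h_{SS},\quad h_{ppp}\quad\text{are positive}.
\end{equation}
A compactly supported change of $h$ that preserves \eqref{eq:BWh} gives another Bethe--Weyl gas. The Lagrangian sound speed is $Z=(-h_{pp})^{-1/2}$, and smooth flows satisfy
\begin{equation}\label{eq:smooth}
p_t+Z^2u_x=0,\qquad u_t+p_x=0,\qquad S_t=0 .
\end{equation}

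\subsection{Shocks}

All our shocks move to the right. A \emph{shock} of speed $j>0$ joins a downstream (left) state $(p,u,S)$ to an upstream state $(p_+,u_+,S_+)$, with $v_+>v$ and
\begin{equation}\label{eq:RH}
p-p_+=j(u-u_+),\qquad u-u_+=j(v_+-v),\qquad h-h_+=\tfrac12(p-p_+)(v+v_+).
\end{equation}
Its Mach number and its \emph{stability constant} are
\begin{equation}\label{eq:Delta}
M=\frac jZ,\qquad \Delta=1+M-(p-p_+)\frac{h_{pS}}{T},
\end{equation}
where $Z$, $h_{pS}$ and $T$ are evaluated downstream. By \eqref{eq:slope} below, $\Delta\ne0$ means that the incoming acoustic wave determines the response of the shock. This is the one-dimensional Lopatinski condition, under which the shock front problem is locally well posed \cite{LiYu}. As the strength tends to zero, $\Delta\to2$. A shock with $\Delta=0$ is called \emph{neutral}.

\subsection{Notation}

We write $a\lesssim b$ or $a=\OO(b)$ for a bound with a constant independent of the small parameters that have not yet been fixed, and $a\sim b$ if $a\lesssim b\lesssim a$. We fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. The blowup point will be $(x,t)=(0,0)$.

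\subsection{Statement of the main theorem}

\begin{theorem}[\bf Main theorem]\label{thm:main}
Let $\bar h$ be a Bethe--Weyl gas, let $(p_*,S_*)$ be a state, and let $\eta>0$. There are a Bethe--Weyl gas $h$, times $t_{\rm in}<t_0<0$, and a weak solution $(p,u,S)$ of \eqref{eq:lag} for this gas on $\R\times[t_{\rm in},0]$, with the following properties.
\begin{enumerate}
\item We have $h=\bar h$ outside the ball of radius $\eta$ about $(p_*,S_*)$. As functions of $(p,S)$, the quantities $h,v,T,Z$ of the two gases differ by less than $\eta$.
\item The data at $t_{\rm in}$ are $C^\infty$, are constant on each side of a compact interval, and have total variation less than $\eta$. The solution stays within $\eta$ of $(p_*,0,S_*)$.
\item The solution is $C^\infty$ for $t<t_0$ and forms a single $C^{\frac13}$ pre-shock at time $t_0$. For $t_0<t<0$ it jumps along exactly one smooth curve $x=X(t)$. It is $C^\infty$ on each side of this curve, except on the particle path issuing from the pre-shock, across which it is continuous. Along the curve,
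\[
Z_+<X'<Z,\qquad S>S_+,\qquad \inf_{t_0<t<0}\Delta>0 .
\]
\item Each of $p(\cdot,t)$, $u(\cdot,t)$ and $S(\cdot,t)$ has total variation $\sim\log(1/|t|)$ as $t\uparrow0$. Near the origin the solution is invariant under $(x,t)\mapsto(x,t)/\lambda$ for some $\lambda>1$. At $t=0$, none of $p,u,S$ has a limit as $x\uparrow0$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:soft} follows. Part (2) is consistent with Glimm's theorem because the gas depends on $\eta$.

\subsection{Outline of the proof of Theorem~\ref{thm:main}}

\begin{enumerate}
\item In \S~\ref{sec:prelim} we record two facts about Hugoniot curves.
\item In \S~\ref{sec:eos} we modify the gas so that $Z$ is independent of $S$ near $(p_*,S_*)$, and so that an arc of a Hugoniot curve is explicit and has $\Delta\sim\eps$.
\item In \S~\ref{sec:cascade} we construct the flow for $-2\le t\le0$. This determines a last, small modification of the gas.
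\item In \S~\ref{sec:formation} we produce the shock present at $t=-2$ from smooth data, and finish the proof.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

The first fact goes back to Weyl \cite{Weyl}.

\begin{lemma}\label{lem:hug}
Fix a downstream state of a Bethe--Weyl gas. For each $v_+\in(v,v+2e/p)$ there is exactly one shock with upstream volume $v_+$. It satisfies $Z_+<j<Z$ and $S>S_+$. The upstream state depends smoothly on $v_+$ and on the downstream state, and tends to the latter as $v_+\downarrow v$. Each of $p_+,u_+,S_+$ is decreasing in $v_+$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:hug}]
The last condition in \eqref{eq:RH} says that
\[
G(v_+,S_+):=e-e_+-\tfrac12(p+p_+)(v_+-v)=0 .
\]
For $v_+\ge v$ we have $\p G/\p S_+<0$. For $v_+$ in the stated range, $G(v_+,S)<0$ because $p_{vv}>0$, and $G(v_+,-\infty)=e-\frac12p(v_+-v)>0$. So there is a unique root $S_+<S$, and it is smooth up to $v_+=v$. It follows that $p>p_+$, and \eqref{eq:RH} determines $j$ and $u_+$.

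On the segment joining the two states in the $(v,p)$ plane, regard $S$ as a function of $v$. Then $p_SS'=Z^2-j^2$, and $p_SS''=-p_{vv}<0$ wherever $S'=0$. The equation $G=0$ says that $\int T\,dS=0$ on the segment. Hence $S'$ has exactly one zero, which is interior, and $Z_+<j<Z$.

Finally, $\p G/\p v_+=\frac12(v_+-v)(Z_+^2-j^2)<0$. So $S_+$ and $p_+$ decrease with $v_+$, and $(u-u_+)^2=(p-p_+)(v_+-v)$ increases.
\end{proof}

Second, if the upstream state is fixed instead, the downstream states form locally a smooth curve. Along it (see \S~\ref{app:slope}),
\begin{equation}\label{eq:slope}
(v_+-v)(1-M^2)\,dp=T(1-M+\Delta)\,dS,\qquad
(u-u_+)(1-M)\Big(du+\frac{dp}Z\Big)=T\Delta\,dS .
\end{equation}

\section{The equation of state}\label{sec:eos}

Fix $\eta'>0$, small in terms of $\eta$, $\bar h$ and $(p_*,S_*)$. We modify $\bar h$ three times in this section and once in \S~\ref{sec:read}. Each modification is supported within $\eta'$ of $(p_*,S_*)$ and changes $h,h_p,h_S,h_{pp}$ by less than $\eta'$. None changes $h,h_p,h_S$ at $(p_*,S_*)$.

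\subsection{A neutral shock}

\begin{lemma}\label{lem:steep}
Let $K,d>0$. There is a Bethe--Weyl gas $h^{(1)}$ such that $h^{(1)}-\bar h$ is supported within $3d$ of $(p_*,S_*)$, vanishes there together with its gradient, and has mixed derivative $\p_p\p_S$ equal to $K$ there. The changes in $h,h_p,h_S,h_{pp}$ can be made arbitrarily small.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:steep}]
Translate $(p_*,S_*)$ to the origin, and assume that $d$ is small. Choose $\theta\in(0,1)$ with $2K\theta<\bar h_{pS}$ on the ball of radius $3d$. Choose $L>0$ and $g\in C_c^\infty(-L,L)$ with $g(0)=0$, $g'(0)=1$ and $-\theta\le g'\le1$. For small $\varrho>0$ let $h^{(1)}=\bar h+f_1+f_2$, where
\[
f_1=K\varrho^4\,g(p/\varrho)\,g(S/\varrho^3),\qquad
f_2=C\varrho\,\chi(p/d)\chi(S/d)\big(\sqrt{S^2+\varrho^6}-\varrho^3\big).
\]
Both functions are $\OO(\varrho)$, as are their derivatives $\p_S,\p_p,\p_p^2,\p_p^3$. Also $\p_p\p_Sf_1\ge-K\theta$ and $\p_p\p_Sf_2=\OO(\varrho)$.

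It remains to consider $h_{SS}$. We have $\p_S^2f_2\ge-\OO(\varrho)$ everywhere. On the support of $f_1$ we have $\p_S^2f_2\ge C(1+L^2)^{-3/2}\varrho^{-2}$, which dominates $|\p_S^2f_1|\le K\|g\|_\infty\|g''\|_\infty\varrho^{-2}$ if $C$ is large. Thus \eqref{eq:BWh} holds for small $\varrho$. The values at the origin are immediate.
\end{proof}

Take a shock of $\bar h$ with downstream state $(p_*,0,S_*)$ and upstream state within $\eta'$ of it. Apply Lemma~\ref{lem:steep} with $d$ so small that the upstream state is unaffected. The same two states then form a shock of $h^{(1)}$, and $\Delta<0$ if $K$ is large.

Now let $v_+$ increase from $v_*=\bar h_p(p_*,S_*)$ in Lemma~\ref{lem:hug}. There is a first value $v_0>v_*$ at which $\Delta=0$. Denote the upstream state of this neutral shock by $(p_0,u_0,S_0)$ and its enthalpy by $h_0$. By monotonicity this state is within $\eta'$ of $(p_*,0,S_*)$. Write $j_*$, $Z_*$ and $M_*=j_*/Z_*\in(0,1)$ for the speed, downstream sound speed and Mach number of the shock.

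All further modifications take place in a ball $\mathcal B$ about $(p_*,S_*)$, of radius less than $\eta'$. We take it so small that $(p_0,S_0)\notin\overline{\mathcal B}$ and
\begin{equation}\label{eq:ball}
|p-p_*|\,h^{(1)}_{pS}(p_*,S_*)<h^{(1)}_S(p_*,S_*)\qquad\text{on }\mathcal B .
\end{equation}

\subsection{A normal form}

Let
\begin{equation}\label{eq:N}
N(p,S)=k_0-\frac{\kappa^2}{6(p+k)^2}+(p+k)\,b(S),
\end{equation}
where $b$ is a quadratic polynomial. We choose the constants so that $N$ and $h^{(1)}$ agree to second order at $(p_*,S_*)$. Namely, $p_*+k=h^{(1)}_S/h^{(1)}_{pS}>0$ and $\kappa=(p_*+k)^2/Z_*$, and then $b,b',b''$ at $S_*$ and $k_0$ are determined by $h^{(1)}_p,h^{(1)}_{pS},h^{(1)}_{SS}$ and $h^{(1)}$. The sound speed of $N$ depends on $p$ only. We set
\[
\ZZ(p)=\frac{(p+k)^2}{\kappa},\qquad \Phi(p)=\int_{p_*}^p\frac{dp'}{\ZZ(p')} .
\]

\begin{lemma}\label{lem:normal}
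There is a Bethe--Weyl gas $h^{(2)}$, arbitrarily close to $h^{(1)}$ in $C^2$, which equals $h^{(1)}$ outside $\mathcal B$ and equals $N$ near $(p_*,S_*)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:normal}]
Let $\varrho$ be the distance to $(p_*,S_*)$. Given $\theta>0$, a slowly varying function of $\log\varrho$ provides a cutoff $0\le\zeta\le1$, supported in $\{\varrho<\theta\}$ and equal to $1$ near $\varrho=0$, with $|D^i\zeta|\le\theta\varrho^{-i}$ for $i=1,2,3$. Put $h^{(2)}=h^{(1)}+\zeta(N-h^{(1)})$. Since $N-h^{(1)}=\OO(\varrho^3)$, the change is $\OO(\theta)$ in $C^2$. Moreover,
\[
h^{(2)}_{ppp}=(1-\zeta)h^{(1)}_{ppp}+\zeta N_{ppp}+\OO(\theta),
\]
and $N_{ppp}=4\kappa^2(p+k)^{-5}>0$. Take $\theta$ small.
\end{proof}

\subsection{An explicit Hugoniot arc}

For $\delta>0$ let $\mathcal Q=\{|p-p_*|<\delta,\ |S-S_*|<\delta\}$. Define
\begin{equation}\label{eq:U}
U_\eps(p)=-\Phi(p)+\eps(p-p_*),\qquad J_\eps(p)=\frac{p-p_0}{U_\eps(p)-u_0}.
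\end{equation}
Note that $J_\eps(p_*)=j_*$.

\begin{lemma}\label{lem:arc}
For every small $\delta>0$ there are $\eps_0,A_0>0$ and Bethe--Weyl gases $h^\eps$, $0\le\eps\le\eps_0$, which equal $h^{(2)}$ outside $\mathcal B$ and are $\OO(\delta)$-close to it in $C^2$, with the following properties.
\begin{enumerate}
\item The sound speed of $h^\eps$ is $\ZZ(p)$ on $\mathcal Q$, and $h^\eps=N$ on $\mathcal Q\cap\{S<S_*-\delta/4\}$.
\item There is a function $\sigma_\eps(p)$, smooth in $(\eps,p)$, with $\sigma_\eps(p_*)=S_*$ and $\sigma_\eps'\sim1$, such that for $|p-p_*|\le A_0$ the state $(p,U_\eps(p),\sigma_\eps(p))$ is joined to $(p_0,u_0,S_0)$ by a shock of speed $J_\eps(p)$. This shock has $\Delta\sim\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:arc}]
By \eqref{eq:RH}, the downstream volume and enthalpy have to be
\[
V_\eps=v_0-\frac{(U_\eps-u_0)^2}{p-p_0},\qquad H_\eps=h_0+\tfrac12(p-p_0)(v_0+V_\eps).
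\]
Since $N_S>0$, the implicit function theorem defines $\sigma_\eps(p)$ for $(\eps,p)$ near $(0,p_*)$ by
\begin{equation}\label{eq:sigma}
N(p,\sigma_\eps)-(p-p_*)N_p(p,\sigma_\eps)=H_\eps-(p-p_*)V_\eps,\qquad\sigma_\eps(p_*)=S_* .
\end{equation}

Compare this with the Hugoniot curve of $h^{(2)}$ through the neutral shock. By \eqref{eq:slope} with $\Delta=0$, that curve can be written as $(p,U^\sharp(p),\sigma^\sharp(p))$, with $(\sigma^\sharp)'(p_*)>0$ and $U^\sharp-U_0=\OO(|p-p_*|^2)$. It satisfies \eqref{eq:sigma} with $U^\sharp$ in place of $U_\eps$. Hence $\sigma_0-\sigma^\sharp=\OO(|p-p_*|^2)$, and $\sigma_\eps'\sim1$ near $(0,p_*)$. We may therefore define $\beta_\eps$ near $S_*$ by
\[
\beta_\eps(\sigma_\eps(p))=V_\eps(p)-N_p(p,\sigma_\eps(p)).
\]
The same comparison gives $\beta_0(S)=\OO(|S-S_*|^2)$. Also $\beta_\eps(S_*)=0$. Set
\[
h^\eps=h^{(2)}+\chi\Big(\frac{p-p_*}{\delta}\Big)\chi\Big(\frac{S-S_*}{\delta^2}\Big)(p-p_*)\beta_\eps(S).
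\]
For $\eps=0$ the added term is $\OO(\delta)$ in $C^2$, and its derivative $\p_p^3$ is $\OO(\delta^2)$. So \eqref{eq:BWh} holds if $\delta$ is small and $\eps_0$ is small in terms of $\delta$. On $\mathcal Q$ the added term is affine in $p$, which gives (1).

For $p$ near $p_*$, the definitions give $h^\eps_p=V_\eps$ and $h^\eps=H_\eps$ at $(p,\sigma_\eps(p))$. Thus \eqref{eq:RH} holds. Along this arc $du+dp/Z=\eps\,dp$, so \eqref{eq:slope} yields $\Delta=\eps J_\eps(1-M)/(1+M-\eps J_\eps)\sim\eps$.
\end{proof}

We fix $\delta$, so small that the square with the same center as $\mathcal Q$ and twice its side lies in $\mathcal B$.

\section{The cascade of pulses}\label{sec:cascade}

Two parameters remain: a small amplitude $A$, and $0<\eps\le A$, which will be small in terms of $A$. In this section the implicit constants depend on neither, unless this is indicated.

\subsection{Characteristic coordinates}

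Set
\[
\Gamma=\frac4{M_*},\qquad s_0=\frac1{16\Gamma},\qquad\lambda=\frac{2\Gamma}{s_0},\qquad I=[2s_0,4s_0],\qquad K=\frac{20}{1-M_*}.
\]
Choose $\psi\in C^\infty(\R)$, supported in $[s_0,1]$, with $\psi'>0$ on $(s_0,\frac12)$, $\psi(\frac12)=1$, and $\psi'\le0$ on $[\frac12,1]$. We prescribe the pressure $P(s)$ behind the shock at time $-s$, and the shock curve, by
\begin{equation}\label{eq:P}
P(s)=p_*+A\varphi(s),\qquad\varphi(s)=\sum_{n\ge0}\psi(\lambda^ns),\qquad X(t)=-\int_0^{-t}J_\eps(P(s))\,ds .
\end{equation}
Ahead of the shock the state is $(p_0,u_0,S_0)$.

Behind the shock we use coordinates $(r,s)$. The backward characteristic with label $s$ leaves the shock at time $-s$. The forward characteristic with label $r>0$ reaches it at time $-r$. We work on the triangle
\[
D=\{0<s<K,\ -Ks<r\le s\},
\]
whose side $r=s$ is the shock. In these coordinates the first two equations of \eqref{eq:smooth} read
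\begin{gather}
p_s+Zu_s=0,\qquad p_r-Zu_r=0,\label{eq:char}\\
x_s=Zt_s,\qquad x_r=-Zt_r .\label{eq:geom}
\end{gather}
Until \S~\ref{sec:read}, $Z$ is an unknown function on $D$.

We prescribe the forward Riemann variable $w=u+\Phi(p)$ on all of $D$. Choose a smooth $\vartheta$, equal to $1$ for $s\le2s_0$ and to $0$ for $s\ge4s_0$, and let
\begin{equation}\label{eq:w}
w(r,s)=\eps A\Big(\psi(r)+\sum_{n\ge0}\psi(\lambda^{n+1}r)\,\vartheta(\lambda^ns)\Big).
\end{equation}
Time increases as $s$ decreases. Thus pulse $n+1$ is switched on in the rectangle
\[
\Pi_n=\lambda^{-n}\Pi,\qquad\Pi=[s_0/\lambda,1/\lambda]\times I .
\]
The following properties are immediate from the supports in \eqref{eq:w}.
\begin{itemize}
\item We have $w(s,s)=\eps A\varphi(s)$, and $w_s$ is supported in $\bigcup_n\Pi_n$.
\item There is $c>0$ such that $w=0$ for $r\le cs$. Moreover $|D^iw|\lesssim\eps As^{-i}$ for each $i$.
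\item On $D\cap\{s\le1\}$, both $w$ and $P$ are invariant under $(r,s)\mapsto(r,s)/\lambda$. We call such functions \emph{scale invariant}.
\end{itemize}

\subsection{The pressure and the sound speed}

\begin{lemma}\label{lem:p}
For small $A$ there are smooth, scale invariant functions $p,u,Z$ on $D$ that satisfy \eqref{eq:char}, $u+\Phi(p)=w$ and $p(s,s)=P(s)$. For each $i$,
\begin{equation}\label{eq:pbounds}
|D^i(p-P(s))|\lesssim\eps As^{-i},\qquad|D^i(Z-\ZZ(p))|\lesssim\eps s^{-i}.
\end{equation}
Outside $\bigcup_n\Pi_n$ we have $Z=\ZZ(p)$. For $r\le cs$ the functions $p,u,Z$ do not depend on $r$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:p}]
With $u=w-\Phi(p)$, the equations \eqref{eq:char} hold if
\begin{equation}\label{eq:HJ}
\frac1Z=\frac1{\ZZ(p)}-\frac{w_s}{p_s},\qquad\Big(\frac2{\ZZ(p)}-\frac{w_s}{p_s}\Big)p_r=w_r ,
\end{equation}
where $w_s/p_s$ is read as $0$ outside the rectangles $\Pi_n$. We solve the second equation for $p$ and define $Z$ by the first.

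If $s\notin\bigcup_n\lambda^{-n}I$, then $w_s=0$ for all $r$, and the solution is given by
\begin{equation}\label{eq:explicit}
2\Phi(p(r,s))=2\Phi(P(s))+w(r,s)-w(s,s).
\end{equation}

Next let $s$ range over a compact interval in $(s_0,\frac12)$ that contains $I$ in its interior. There $\psi'\gtrsim1$. For $\tilde p=(p-p_*)/A$ the problem has the form
\[
\tilde p_r=\eps F(r,s,\tilde p,\tilde p_s),\qquad\tilde p(s,s)=\psi(s),
\]
on a bounded range of $r$. The function $F$ is smooth for $(\tilde p,\tilde p_s)$ near $(\psi(s),\psi'(s))$, uniformly in $A$ and $\eps$. For small $\eps$, the method of characteristics gives a smooth solution with $\tilde p-\psi=\OO(\eps)$ in each $C^i$. Outside the interior of $I$ the function $F$ does not depend on $\tilde p_s$. So the characteristics there are the lines $s=\text{const}$, and the solution agrees with \eqref{eq:explicit}.

Near $\lambda^{-n}I$ we define $p$ by scaling. The bounds follow from scale invariance. Finally, $p_r=0$ wherever $w_r=0$.
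\end{proof}

On the diagonal, $u=\eps(P-p_*)-\Phi(P)=U_\eps(P)$, as required by Lemma~\ref{lem:arc}.

\subsection{Inversion of the characteristic map}

We now solve \eqref{eq:geom}. Let $\Psi_*$ be the invertible linear map
\[
\Psi_*(r,s)=\tfrac12\Big(Z_*\big[(1-M_*)r-(1+M_*)s\big],\ -(1-M_*)r-(1+M_*)s\Big).
\]

\begin{lemma}\label{lem:map}
There is a Lipschitz solution $\Psi=(x,t)$ of \eqref{eq:geom} on $D$, smooth for $r\ne0$, with
\[
\Psi(s,s)=(X(-s),-s),\qquad|D\Psi-D\Psi_*|\lesssim A .
\]
For $s\le1$ it satisfies $\Psi(r/\lambda,s/\lambda)=\Psi(r,s)/\lambda$. For small $A$ it is bi-Lipschitz onto its image, and $p,u,Z$ are smooth functions of $(x,t)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:map}]
We look for $\Psi$ in the form
\[
dx=Z^{1/2}(f\,dr-g\,ds),\qquad dt=-Z^{-1/2}(f\,dr+g\,ds),
\]
which implies \eqref{eq:geom}. Both forms are closed if
\begin{equation}\label{eq:fg}
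f_s=-\frac{Z_r}{2Z}\,g,\qquad g_r=-\frac{Z_s}{2Z}\,f .
\end{equation}
On the diagonal we impose
\[
f=\tfrac12Z^{1/2}\big(1-J_\eps(P)/Z\big),\qquad g=\tfrac12Z^{1/2}\big(1+J_\eps(P)/Z\big),
\]
so that $dt=-ds$ and $dx=-J_\eps(P)\,ds$ along it.

For $r>0$ this is a linear Cauchy problem with smooth coefficients, and each point depends on a compact triangle with base on the diagonal. It has a unique smooth solution, which is scale invariant. By Lemma~\ref{lem:p}, $|Z_s|\lesssim A/s$ and $|Z_r|\lesssim\eps/s$, and $Z_r=0$ for $s\ge r/c$. Therefore
\[
\int_r^s|Z_r(r,s')|\,ds'+\int_r^s|Z_s(r',s)|\,dr'\lesssim A .
\]
Integrating \eqref{eq:fg} and taking suprema over the triangle of dependence, we obtain
\begin{equation}\label{eq:fgb}
f=\tfrac12Z_*^{1/2}(1-M_*)+\OO(A),\qquad g=\tfrac12Z_*^{1/2}(1+M_*)+\OO(A).
\end{equation}

For $r\le0$, where $Z_r=0$, set $f=\frac12Z_*^{1/2}(1-M_*)$. Extend $g$ continuously across $r=0$ by the second equation of \eqref{eq:fg}. Since $|r|\le Ks$, the bounds \eqref{eq:fgb} persist. The two forms are bounded and closed in the sense of distributions. Integrating them from the origin gives $\Psi$. It is bi-Lipschitz for small $A$ because $D$ is convex.

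It remains to check smoothness of $p,u,Z$ across the image of $r=0$. For $r<cs$ we have $Z=Z(s)$, so $Y=x+Z(s)t$ does not depend on $r$. Evaluating at a positive $r$ shows that $Y$ is smooth in $s$. Moreover $Y'-Z't=2Zt_s\ne0$. So the equation $x+Z(s)t=Y(s)$ defines $s$ as a smooth function of $(x,t)$, and in this region $p,u,Z$ are smooth functions of $s$.
\end{proof}

Let
\[
\Omega=\{-2\le t\le0,\ x\le X(t)\}\setminus\{(0,0)\}.
\]
Since $|\Psi-\Psi_*|\lesssim As$, the side $r=-Ks$ of $D$ is mapped into $\{t>0\}$. Hence $\Psi(D)$ covers the part of $\Omega$ between the shock and the characteristic $s=K$. Points of $\Omega$ with $s\ge K/2$ have $r<0$, and there $(p,u,Z)=(p_*,0,Z_*)$ by \eqref{eq:explicit}. We extend by these constants to the rest of $\Omega$. By \eqref{eq:char} and \eqref{eq:geom},
\begin{equation}\label{eq:almost}
p_t+Z^2u_x=0,\qquad u_t+p_x=0\qquad\text{on }\Omega .
\end{equation}

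The particle $x<0$ crosses the shock at the time $-a$ defined by $X(-a)=x$. We give it the entropy
\begin{equation}\label{eq:S}
S(x)=\sigma_\eps(P(a)).
\end{equation}
Regard $a$ as a function on $D$. By Lemma~\ref{lem:map},
\begin{equation}\label{eq:a}
a(s,s)=s,\qquad -a_r\sim1,\qquad|a_s|\lesssim1,\qquad s\le a\le\Gamma s\quad\text{where }t\le0 .
\end{equation}
For the last inequality, note that $-x=Z_*\big(t+(1+M_*)s\big)+\OO(As)$ and $-x=j_*a\,(1+\OO(A))$. For small $A$, all the states $(p,S)$ lie in $\mathcal Q$. We now fix $A$.

\subsection{Recovering the equation of state}\label{sec:read}

We must show that $Z$ is a function of the state. Let $\Theta=(p,S)$, regarded as a map on $D$.

\begin{lemma}\label{lem:inj}
For small $\eps$, the map $\Theta$ is a diffeomorphism on a neighborhood of $\Pi$. If a point of $\Omega$ has its state in $\Theta(\Pi)$, then it lies in $\Psi(\Pi_n)$ for some $n\ge0$.
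\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:inj}]
Near $\Pi$ we have $p_s\sim A$ and $|p_r|\lesssim\eps A$. On $\Pi$, \eqref{eq:a} gives $2s_0\le s<a\le\frac14$ and $a-s\gtrsim1$. So $S$ is a function of $a$ with positive derivative there, and $\Theta$ is a local diffeomorphism by \eqref{eq:a}. We also have
\begin{equation}\label{eq:gap}
\psi(s)\gtrsim1,\qquad\psi(a)-\psi(s)\gtrsim1\qquad\text{on }\Pi .
\end{equation}
In particular, the constant extension does not take values in $\Theta(\Pi)$.

Suppose that $\Theta(r,s)=\Theta(r',s')$, where $(r',s')\in\Pi$ and $t(r,s)\le0$. Let $a,a'$ be the corresponding values of $a$. By \eqref{eq:S} and \eqref{eq:pbounds},
\[
\varphi(a)=\psi(a'),\qquad\varphi(s)=\psi(s')+\OO(\eps).
\]
By \eqref{eq:gap}, $0<\varphi(s)<\varphi(a)$. The supports of consecutive terms of $\varphi$ are separated by the factor $\lambda s_0=2\Gamma$, while $s\le a\le\Gamma s$. So $s$ and $a$ lie in the support of the same term, say the $n$th. By scale invariance we may multiply $(r,s)$ by $\lambda^n$ and assume that $n=0$.

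Since $s<a$ and $\psi(s)<\psi(a)$, we have $s<\frac12$. Hence $s=s'+\OO(\eps)$. Then $a\le\Gamma s<\frac12$, and hence $a=a'$. Now \eqref{eq:a} gives $|r-r'|\lesssim|s-s'|$. So the segment between the two points lies near $\Pi$, and equality of the pressures gives $|s-s'|\lesssim\eps|r-r'|$. Therefore $(r,s)=(r',s')$.

This proves the second claim, and shows that $\Theta$ is injective on the compact set $\Pi$. The first claim follows.
\end{proof}

The function $\ZZ(p)^{-2}-Z^{-2}$ is smooth, and near $\Pi$ it is supported in $\Pi$. We may therefore define $m\in C_c^\infty(\mathcal Q)$ by
\[
m\circ\Theta=\ZZ(p)^{-2}-Z^{-2}\quad\text{on }\Pi,\qquad m=0\quad\text{outside }\Theta(\Pi).
\]
The coefficients and data of \eqref{eq:fg} are bounded in each $C^i$ on the triangle of dependence of $\Pi$, uniformly in $\eps$. The same then holds for $\Theta$ and its inverse, so \eqref{eq:pbounds} gives $\|m\|_{C^3}\le C(A)\eps$. The gas of Theorem~\ref{thm:main} is
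\begin{equation}\label{eq:h}
h(p,S)=h^\eps(p,S)+\chi\Big(\frac{p-p_*}\delta\Big)\int_p^\infty(p'-p)\,m(p',S)\,dp' .
\end{equation}
As $\eps\to0$, it converges in $C^3$ to the gas $h^\eps|_{\eps=0}$, from which it differs only on a fixed compact set. So it is a Bethe--Weyl gas for small $\eps$. We fix such an $\eps>0$.

\begin{proposition}\label{prop:cascade}
For the gas \eqref{eq:h}, the flow just constructed is a weak solution of \eqref{eq:lag} on $\R\times[-2,0]$. For $t<0$ it is smooth on each side of the shock $x=X(t)$, along which $\Delta\sim\eps$. It satisfies part {\rm(4)} of Theorem~\ref{thm:main}. It remains a solution, with the same $p$ and $u$, if $S$ is replaced on $\{x<X(-2)\}$ by any continuous function of $x$ with values in $(S_*-\delta,S_*]$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:cascade}]
On $\mathcal Q$ we have $-h_{pp}=\ZZ(p)^{-2}-m$. On each $\Psi(\Pi_n)$ this equals $Z^{-2}$, by the definition of $m$ and scale invariance. Elsewhere in $\Omega$ we have $m(p,S)=0$ by Lemma~\ref{lem:inj}, and $Z=\ZZ(p)$ by Lemma~\ref{lem:p}. So $Z$ is the sound speed of $h$ throughout $\Omega$, and \eqref{eq:almost} becomes \eqref{eq:smooth}.

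By \eqref{eq:gap}, the support of $m$ is a compact subset of $\{S>S_*,\ p<\sigma_\eps^{-1}(S)\}$. Hence $h=h^\eps$ near the arc $S=\sigma_\eps(p)$ and near $\{S\le S_*\}$. The first fact and Lemma~\ref{lem:arc}(2) give the jump conditions and $\Delta\sim\eps$. The second and Lemma~\ref{lem:arc}(1) give the last assertion.

At time $t<0$, the labels $a$ and $s$ are monotone in $x$ behind the shock, and each takes all values in $[|t|,1]$. On this interval $\varphi$ passes from $0$ to $1$ and back $\log_\lambda(1/|t|)+\OO(1)$ times. Since
\[
S=\sigma_\eps(p_*+A\varphi(a)),\qquad p=p_*+A\varphi(s)+\OO(\eps A),\qquad u=-\Phi(p)+\OO(\eps A),
\]
each passage adds a fixed positive amount to the variation of each of $S$, $p$ and $u$. At $t=0$ the labels tend to $0$ as $x\uparrow0$, so the same formulas show that there are no limits.

For the upper bound, Lemmas~\ref{lem:p} and~\ref{lem:map} give $|\p_x(p,u,S)|\lesssim1/s\lesssim1/|x|$ in $\Omega$. There $|x|\gtrsim|t|$, and the flow is constant for large $|x|$. The invariance under scaling follows from the same lemmas.
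\end{proof}

For $t$ near $-2$, the shock joins the constant states $(p_*,0,S_*)$ and $(p_0,u_0,S_0)$. By \eqref{eq:explicit}, the only other wave is the pulse $2\Phi(p)=2u=\eps A\psi(r)$. It lies at a positive distance behind the shock and has variation $\OO(\eps A)$.

\section{Formation of the shock}\label{sec:formation}

The gas is now \eqref{eq:h}. It remains to produce the shock at $t=-2$ from smooth data. We first form a very weak shock. We then strengthen it by waves placed ahead of it, in such a way that it emits no sound.

\begin{definition}
Consider a shock $(W_-,W_+)$ with $W_-=(p_*,0,S_-)$. A \emph{formation} of this shock is a weak solution on a compact time interval such that:
\begin{itemize}
\item its data are $C^\infty$ and constant on each side of a compact interval;
\item it has one pre-shock and one shock, with the properties in Theorem~\ref{thm:main}{\rm(3)};
\item near the final time it equals $W_+$ ahead of the shock and $(p_*,0,S(x))$ behind it, where $S(x)\in(S_*-\delta,S_*]$ and $S=S_-$ near the shock.
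\end{itemize}
Its \emph{cost} is the total variation of its data.
\end{definition}

Translations and dilations of $(x,t)$ take formations to formations and preserve the cost.

\subsection{The pre-shock}

\begin{lemma}\label{lem:birth}
There is a formation with arbitrarily small cost whose values are arbitrarily close to $(p_*,0,S_*-\delta/2)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:birth}]
Near this state $h=N$. We look for a flow with $u=\Phi(p)$. Where it is smooth, \eqref{eq:smooth} reduces to $S_t=0$ and the scalar law
\begin{equation}\label{eq:scalar}
u_t+\big(\Phi^{-1}(u)\big)_x=0 ,
\end{equation}
whose flux is strictly convex. By \S~\ref{app:N}, an entropy shock of \eqref{eq:scalar} satisfies all of \eqref{eq:RH} provided that
\begin{equation}\label{eq:bjump}
b(S)-b(S_+)=\frac{\kappa^2(p-p_+)^3}{3(p+k)^3(p_++k)^3}.
\end{equation}
Since $b'=h_{pS}>0$, this determines $S>S_+$ for weak shocks. We take $S=S_*-\delta/2$ initially, and use \eqref{eq:bjump} for the particles that cross the shock.

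Take small, smooth, nonincreasing data for \eqref{eq:scalar}, equal to $0$ for $x\le-1$ and constant for $x\ge1$. Choose them so that the characteristic speed $\mathsf c(y)$ at the initial point $y$ satisfies $\mathsf c''<0$ on $(-1,0)$, $\mathsf c''>0$ on $(0,1)$, and $\mathsf c'''(0)>0$. The map $y\mapsto y+t\mathsf c(y)$ first degenerates at $y=0$ and $t=-1/\mathsf c'(0)$. The degeneracy is cubic, so $p$ and $u$ form a $C^{\frac13}$ cusp.

At later times this map is decreasing on exactly one interval, at whose endpoints $\mathsf c''\ne0$. By the Lax--Oleinik formula \cite[Chapter~11]{Dafermos}, there is exactly one shock. The labels of the two characteristics that reach it lie strictly outside this interval, because the endpoints are inflection points of the minimized function. So the shock and its traces are smooth, by the implicit function theorem.

The strength of the shock is nondecreasing and $1+t\mathsf c'\le1$. Hence the two labels move outward at a rate bounded below, and they leave $[-1,1]$ in finite time. From then on $p$ and $u$ are constant on each side. Since the shock is weak, $\Delta>1$.
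\end{proof}

\subsection{Strengthening the shock}

\begin{lemma}\label{lem:path}
Let $(W_-(\tau),W_+(\tau))$, $0\le\tau\le1$, be a smooth path of shocks with $\Delta>0$, where $W_-(\tau)=(p_*,0,S_-(\tau))$ and $S_-(\tau)\in(S_*-\delta,S_*]$. Suppose that the first shock has a formation, and let $\nu>0$. Then the last shock has a formation whose cost is larger by at most
\[
C_0\int_0^1|W_+'(\tau)|\,d\tau+\nu .
\]
Each of its values is a value of the given formation or lies within $\nu$ of some $W_\pm(\tau)$. The constant $C_0$ depends only on upper and lower bounds for $Z(W_+)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:path}]
Divide $[0,1]$ into intervals of small length $\mu$, and consider one of them, $[\tau_0,\tau_0+\mu]$. Assume that the shock $\tau_0$ has a formation. Let $\tau(t)=\tau_0+\mu\omega(t)$, where $\omega$ is a fixed smooth nondecreasing function, equal to $0$ for $t\le\frac13$ and to $1$ for $t\ge\frac23$. Let $X(0)=0$ and let $X'(t)=j(\tau(t))$ be the shock speed.

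Behind this curve take the state $(p_*,0,S(x))$, with $S(X(t))=S_-(\tau(t))$ for $0\le t\le1$. It solves \eqref{eq:smooth}.

Ahead of the curve, write \eqref{eq:smooth} as $W_t+\mathcal A(W)W_x=0$, and put $y=x-X(t)$. We solve
\[
W_y+\big(\mathcal A(W)-X'(t)\big)^{-1}W_t=0,\qquad W|_{y=0}=W_+(\tau(t)),\quad t\in\R,
\]
with $y$ as the evolution variable. This system is strictly hyperbolic, since $j-Z_+$ is bounded below on the path. For any fixed $Y$ and small $\mu$, uniformly in $\tau_0$, it has a smooth solution on $0\le y\le Y$. In $C^1$ this solution equals $W_+(\tau_0)+\mu\widetilde W+\OO(\mu^2)$, where $\widetilde W$ solves the linearized problem. The function $\widetilde W$ is a sum of three monotone traveling waves, whose amplitudes are the characteristic components of $W_+'(\tau_0)$.

Along every characteristic, $t$ decreases at a rate bounded below as $y$ increases. So $W=W_+(\tau_0+\mu)$ for $t\ge\frac23$. If $Y$ is large, the same holds for $t\ge0$ and $y\ge Y/2$, and we extend $W$ by this constant. We obtain a solution for $0\le t\le1$. At $t=0$ it is smooth ahead of the shock and equals $W_+(\tau_0)$ on some interval $0<x<d$. Its variation on $x>0$ is at most $C_0\mu|W_+'(\tau_0)|+\OO(\mu^2)$.

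We continue this solution backward for a short time. On $x\ge d/2$ we use local existence of smooth solutions. On $x\le d/2$ we use the formation of the shock $\tau_0$, translated to end at $(0,0)$ and scaled down. If the scale is small enough, both solutions equal $W_+(\tau_0)$ near $x=d/2$, and the values and variation of the first change arbitrarily little. The entropy that the formation leaves on $x<0$ is kept for $t\ge0$.

This is a formation of the shock $\tau_0+\mu$. The lemma follows by induction over the intervals, once $\mu$ is small.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We first check that, for the gas $h$, every shock with downstream state $(p_*,0,S_*)$ and $v_+\in(v_*,v_0]$ has $\Delta>0$. At $(p_*,S_*)$ the gases $h$ and $h^{(1)}$ have the same values of $h,v,T,Z$. For $v_+=v_0$, the stability constant is zero for $h^{(1)}$ and positive for $h$. By \eqref{eq:Delta}, this means that $h_{pS}<h^{(1)}_{pS}$ at $(p_*,S_*)$. If the upstream state lies outside $\mathcal B$, the shock is also a shock of $h^{(1)}$. Its stability constant for $h^{(1)}$ is nonnegative by the choice of $v_0$, so for $h$ it is positive. If the upstream state lies in $\mathcal B$, then $\Delta>0$ by \eqref{eq:ball}.

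Start from a very weak shock given by Lemma~\ref{lem:birth}, and apply Lemma~\ref{lem:path} twice. On the first path, raise $S_-$ to $S_*$ and keep $v_+-v$ fixed. These shocks are weak, so $\Delta>1$, and the path $W_+$ has length at most $\delta<\eta'$. On the second path, keep the downstream state fixed and raise $v_+$ to $v_0$. By the monotonicity in Lemma~\ref{lem:hug}, this path has length at most $3\eta'$. Since $Z$ is close to the sound speed of $\bar h$, the constant $C_0$ depends only on $\bar h$ and $(p_*,S_*)$.

We obtain a formation of the shock joining $(p_*,0,S_*)$ to $(p_0,u_0,S_0)$. Its cost, and the distance of its values from $(p_*,0,S_*)$, are at most $C\eta'$, with $C$ depending only on $\bar h$ and $(p_*,S_*)$.

Translate this formation to end at $(X(-2),-2)$, and scale it down. Continue the incoming pulse of \S~\ref{sec:cascade} backward from $t=-2$ as a smooth simple wave, in gas of entropy $S_*-\delta/2$. If the scale is small enough, the pulse and the formation are separated by a constant state, so together they form a solution with smooth data. For $t\ge-2$ use Proposition~\ref{prop:cascade}, with the entropy on $x<X(-2)$ replaced by that of the formation. This replacement adds a constant to the variation and has no effect near the origin.

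The resulting solution satisfies (3) and (4). Parts (1) and (2) hold because $\eta'$, $A$ and $\eps$ are small. \qed

\appendix
\section{Basic identities}

\subsection{The tangent to the Hugoniot curve}\label{app:slope}

Differentiate \eqref{eq:RH} with the upstream state fixed, and use $dh=v\,dp+T\,dS$. This gives
\[
2T\,dS=(v_+-v)(dp+j^2dv),\qquad 2j\,du=dp-j^2dv .
\]
Here $j^2dv=-M^2dp+j^2h_{pS}\,dS$, and $(v_+-v)j^2h_{pS}=T(1+M-\Delta)$ by \eqref{eq:Delta}. The first identity in \eqref{eq:slope} follows. Since $M<1$, it also shows that the downstream states form a smooth curve parametrized by $S$. For the second identity,
\[
2(u-u_+)\Big(du+\frac{dp}Z\Big)=(v_+-v)(1+M)^2dp-T(1+M-\Delta)\,dS=\frac{2T\Delta}{1-M}\,dS .
\]

\subsection{Shocks of the normal form}\label{app:N}

Let $q=p+k$. For the gas \eqref{eq:N},
\[
v=\frac{\kappa^2}{3q^3}+b(S),\qquad N=k_0+qv-\frac{\kappa^2}{2q^2},\qquad\Phi=\text{const}-\frac\kappa q .
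\]
A shock of \eqref{eq:scalar} has $u-u_+=\kappa(q-q_+)/(qq_+)$ and $j=qq_+/\kappa$, and satisfies the first condition in \eqref{eq:RH}. The second condition is
\[
v_+-v=\frac{\kappa^2(q-q_+)}{q^2q_+^2}.
\]
It is equivalent to \eqref{eq:bjump}, because $q^3-q_+^3-3qq_+(q-q_+)=(q-q_+)^3$. The third condition then holds automatically:
\[
N-N_+-\tfrac12(q-q_+)(v+v_+)=\tfrac12(q+q_+)(v-v_+)+\frac{\kappa^2(q^2-q_+^2)}{2q^2q_+^2}=0 .
\]
Thus the shock and rarefaction curves of $N$ have the same projection to the $(p,u)$ plane, a property analogous to the one studied by Temple \cite{Temple83}.

\end{document}
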